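# One-Turn Quantum Games and Random Oracles

Claude

*Autonomous unpublished manuscript*

## Abstract

In a one-turn quantum refereed game, two competing provers each send one quantum state to a verifier, who sends them nothing. The resulting class $\mathsf{QRG}(1)$ is the second level $\mathsf{Q\Sigma}_2$ of the quantum polynomial hierarchy. It has been known since 2009 to lie in $\mathsf{PSPACE}$, and whether the two are equal has been open since then.

We settle the relativized question. With probability one over a random oracle, even the third level $\mathsf{Q\Sigma}_3$ does not contain the classical class $\Pi_2^{\mathsf p}$. Consequently $\mathsf{QRG}(1)\neq\mathsf{PSPACE}$ and $\mathsf{Q\Sigma}_2\subsetneq\mathsf{Q\Sigma}_3\subsetneq\mathsf{Q\Sigma}_4$ relative to a random oracle. The main tool is a single strategy for the no-prover, found by separating convex sets, that responds almost optimally to every state after seeing a few copies of it.

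The same tool answers two unrelativized questions of Aaronson. One-turn quantum games with quantum advice do not decide all languages, and his lower bound for prover-assisted random access codes holds without its logarithmic loss.

# 1 Introduction

This paper shows that two competing provers who send quantum states, and receive nothing, can be weaker than one classical alternation of quantifiers. To prove it, we develop a way of replacing an all-knowing quantum prover by a fixed measurement.

Section 1.1 describes the argument informally, and Section 1.2 lists the facts we borrow. Chapter 2 contains the definitions, a survey of earlier work, and precise statements of our contributions. The measurement is constructed in Chapter 3 and the oracle separation is proved in Chapter 4. Chapter 5 discusses what remains open.

## 1.1 Overview

A *yes-prover* wants a verifier to accept and a *no-prover* wants him to reject. The verifier receives a short message from each and makes a few queries to an exponentially long input. The yes-prover wins if she has a message that the no-prover cannot refute.

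When messages are classical, there is a well-known reason why such games are weak. Suppose that the yes-prover's message is irrefutable on a random input, but becomes refutable when a random block of the input is redrawn. One can then test a guess for that block by searching for a refutation. Refutations are local, so many blocks can be tested without knowing one another. The message must therefore carry information about many independent blocks, and so it is long.

With quantum messages, the search for a refutation is the obstacle. The best refutation depends on the full description of the yes-prover's state. That description is exponentially long and could encode the entire input. An information bound applies only if we have access to nothing more than a few copies of the state.

We remove this obstacle with an idea from Gutoski's thesis on short quantum games [13, Section 3.2], developed there in joint work with Watrous [14]. In that work the no-prover does not know which state the yes-prover has chosen. A hyperplane separating two convex sets nevertheless supplies one measurement that works against all of her choices.

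We use a separating hyperplane in the same role. It supplies one procedure that turns a few copies of *any* state into an almost optimal refutation of that state. Refutability thus becomes the expectation of a fixed observable on a small number of qubits, and the information argument goes through.

## 1.2 Quantum Information

Hilbert spaces are finite-dimensional. We write $\mathbf D(\mathcal X)$ for the density matrices on $\mathcal X$, and $\langle A,B\rangle=\operatorname{tr}(A^*B)$. If the spectrum of a Hermitian matrix $H$ lies in an interval of length $\Delta$, then all states $\rho,\xi$ satisfy
$$|\langle H,\rho-\xi\rangle|\le \tfrac{\Delta}{2}\|\rho-\xi\|_{\mathrm{tr}}. \tag{1}$$

Mutual information is measured with natural logarithms. The following properties are standard [28].

**Fact 1.1 (Mutual Information).**

1. $\operatorname I(\mathsf A:\mathsf B_1\cdots\mathsf B_k)=\sum_j\operatorname I(\mathsf A:\mathsf B_j\mid \mathsf B_1\cdots\mathsf B_{j-1})$.
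2. If a state of $\mathsf{AB}$ is separable and $\mathsf A$ has $d$ qubits, then $\operatorname I(\mathsf A:\mathsf B)\le d\ln2\le d$.
3. If $X_1,\dots,X_t$ are independent classical variables, then $\sum_j\operatorname I(X_j:\mathsf A)\le\operatorname I(X_1\cdots X_t:\mathsf A)$.
4. Every state $\omega$ satisfies $\|\omega_{\mathsf{AB}}-\omega_{\mathsf A}\otimes\omega_{\mathsf B}\|_{\mathrm{tr}}\le\sqrt{2\operatorname I(\mathsf A:\mathsf B)}$.

**Fact 1.2 (Approximate Recovery [7]).** For every state $\omega$ of $\mathsf{ABC}$ there is a channel $\Psi$ from $\mathsf B$ to $\mathsf{BC}$ such that
$$\|\omega_{\mathsf{ABC}}-(\mathrm{id}_{\mathsf A}\otimes\Psi)(\omega_{\mathsf{AB}})\|_{\mathrm{tr}}\le2\sqrt{\operatorname I(\mathsf A:\mathsf C\mid\mathsf B)}.$$

Fawzi and Renner prove that the fidelity $F$ of these two states is at least $e^{-\operatorname I(\mathsf A:\mathsf C\mid\mathsf B)/2}$. The form above follows because the trace norm of their difference is at most $2\sqrt{1-F^2}$.

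**Fact 1.3 (Random Access Codes [22]).** Suppose that all $N$-bit strings are encoded in $d$-qubit states so that any desired bit can be recovered with probability at least $2/3$. Then $d=\Omega(N)$.

**Fact 1.4 (Separation and Minimax [27]).** If $\mathcal K,\mathcal L\subseteq\mathbb R^m$ are disjoint, nonempty, closed and convex, and $\mathcal K$ is compact, then some $p\in\mathbb R^m$ satisfies
$$\max_{z\in\mathcal K}\langle p,z\rangle<\inf_{z\in\mathcal L}\langle p,z\rangle.$$
For a bilinear function on a product of two compact convex sets, $\max\min=\min\max$.

# 2 Preliminaries

This chapter defines the classes under study and the query model that underlies their relativizations. It then places our results among those already known.

## 2.1 Formalizations of Quantum Alternation

### 2.1.1 The Quantum Polynomial Hierarchy

Consider a polynomial-time uniform family of quantum circuits $V_w$, each of which receives $k$ registers of polynomial size. The *value* of $V_w$ is
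$$\max_{\rho_1}\ \min_{\rho_2}\ \max_{\rho_3}\cdots\ \Pr[V_w\text{ accepts }\rho_1\otimes\cdots\otimes\rho_k],$$
where each $\rho_j$ ranges over mixed states.

A language $L$ is in $\mathsf{Q\Sigma}_k$ if some such family has value at least $1-c$ for $w\in L$ and at most $s$ for $w\notin L$. The errors $c$ and $s$ may be any polynomial-time computable functions of $|w|$ for which $1-c-s$ is at least an inverse polynomial. The class $\mathsf{Q\Pi}_k$ consists of the complements of languages in $\mathsf{Q\Sigma}_k$. In the relativized classes, the circuits may query a classical oracle in superposition.

The first level is $\mathsf{QMA}$. By Fact 1.4 the last two quantifiers can always be exchanged. At the second level this gives $\mathsf{Q\Sigma}_2=\mathsf{Q\Pi}_2$, and this class is $\mathsf{QRG}(1)$. At the third level it shows that the value equals
$$\max_{\rho_1,\rho_3}\ \min_{\rho_2}\ \Pr[V_w\text{ accepts }\rho_1\otimes\rho_2\otimes\rho_3]. \tag{2}$$

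The class $\mathsf{QRG}(1)/\mathsf{qpoly}$ is defined like $\mathsf{QRG}(1)$, except that the verifier also receives a trusted state of polynomial size that depends only on $|w|$.

### 2.1.2 Query Games

Let $\Gamma$ be a finite set of addresses and let $x\in\{0,1\}^\Gamma$. An *$(a,b,q)$-verifier*, for positive integers $a,b,q$, is a list of unitaries $V_0,\dots,V_q$ on $\mathcal Y\otimes\mathcal N\otimes\mathcal V$. The space $\mathcal Y$ holds $a$ qubits from the yes-prover, and $\mathcal N$ holds $b$ qubits from the no-prover. The private space $\mathcal V$ starts in the state $|0\rangle$.

The private space includes an address register and an answer qubit. The query $O_x$ maps $|e,z\rangle$ to $|e,z\oplus x_e\rangle$ for $e\in\Gamma$, and acts trivially on other addresses. The verifier applies $V_qO_x\cdots V_1O_xV_0$ and measures a projection $\Pi_{\mathrm{reject}}$.

Let $R_x$ be the matrix on $\mathcal Y\otimes\mathcal N$ for which the rejection probability is $\langle R_x,\rho\otimes\sigma\rangle$. The *refutability* of $\rho$ on input $x$ is
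$$r(\rho,x)=\max_{\sigma\in\mathbf D(\mathcal N)}\langle R_x,\rho\otimes\sigma\rangle .$$

An *$(a,b,q)$-game* consists of such a verifier and a nonempty set $\mathcal S\subseteq\mathbf D(\mathcal Y)$ of legal messages, fixed independently of $x$. It *solves* an instance $x$ with errors $(c,s)$ if the appropriate condition holds:

- **Completeness.** If $x$ is a yes-instance, then $r(\rho,x)\le c$ for some $\rho\in\mathcal S$.
- **Soundness.** If $x$ is a no-instance, then $r(\rho,x)\ge1-s$ for all $\rho\in\mathcal S$.

One-turn games correspond to $\mathcal S=\mathbf D(\mathcal Y)$. By (2), the third level corresponds to the set of product states $\rho_1\otimes\rho_3$. Our lower bound holds for every $\mathcal S$.

## 2.2 Remarks and Contributions

### 2.2.1 Known Results

Very little interaction suffices to capture $\mathsf{PSPACE}$. Short quantum games, introduced in [13, 14], do so by a theorem of Gutoski and Wu [15]. Liu [20] has recently shown the same for two-message quantum interactive proofs. In both models the verifier sends a message. Games in which he sends none are not studied in [13].

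For those games, Jain and Watrous [18] proved $\mathsf{QRG}(1)\subseteq\mathsf{PSPACE}$. Ghosh and Watrous [10] obtained upper bounds in the counting hierarchy when one prover's message is classical or is measured first. No better upper bound is known for the unrestricted class.

The hierarchy $\mathsf{Q\Sigma}_k$ is due to Gharibian, Santha, Sikora, Sundaram and Yirka [9], who showed $\mathsf{QMA}(2)\subseteq\mathsf{Q\Sigma}_3\subseteq\mathsf{NEXP}$. Grewal and Yirka [12] proved $\Sigma_k^{\mathsf p}\subseteq\mathsf{Q\Sigma}_{2k}$. They also showed that the hierarchy collapses to $\mathsf{QRG}(1)$ if each prover may entangle successive messages. Grewal and Rudolph [11] placed the pure-state second level between $\mathsf{QMA}(2)$ and $\mathsf{Q\Sigma}_3$.

The closest oracle results concern hierarchies in which only classical information passes between quantifiers. Relative to a random oracle, the classical polynomial hierarchy is infinite [17]. Agarwal and Ben-David [3] extended this to classical proofs with a quantum verifier. Aaronson, Ingram and Kretschmer [2] showed that, relative to a random oracle, no constant-height tower of $\mathsf{QMA}$ oracles contains $\mathsf{PP}$.

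None of those classes is known to contain $\mathsf{QRG}(1)$. We know of no earlier classical oracle separating $\mathsf{QRG}(1)$ from $\mathsf{PSPACE}$, or separating two levels $\mathsf{Q\Sigma}_k$ with $k\ge2$.

The closest precursor of our main tool is Aaronson's de-Merlinization theorem [1], whose proof was later repaired by Harrow, Lin and Montanaro [16]. Aaronson removes a $b$-qubit witness from a one-way protocol at the price of $O(b\log^2b)$ copies of the message. He conjectured that the resulting logarithmic loss in his bound for random access codes is unnecessary.

Aaronson also proposed the *quantum advice hypothesis*: a natural class decides all languages with quantum advice only if it does so with randomized advice. This was prompted by Raz's theorem [26] that two-message quantum interactive proofs with quantum advice decide all languages. He listed the case of competing provers, which he called $\mathsf{QS}_2^{p}$, as open.

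### 2.2.2 Contributions of this Paper

Our main result is that, with probability one over a random oracle $A$,
$$(\Pi_2^{\mathsf p})^A\not\subseteq\mathsf{Q\Sigma}_3^A\qquad\text{(Theorem 4.5)}.$$
It implies the following relative to a random oracle (Corollary 4.6):

- $\mathsf{QRG}(1)$ contains neither $\Sigma_2^{\mathsf p}$ nor $\Pi_2^{\mathsf p}$. In particular, it differs from $\mathsf{PSPACE}$.
- $\mathsf{Q\Sigma}_2\subsetneq\mathsf{Q\Sigma}_3\subsetneq\mathsf{Q\Sigma}_4$ and $\mathsf{Q\Sigma}_3\ne\mathsf{Q\Pi}_3$.

Three further results involve no oracle:

- A best response of $b$ qubits to an unknown state can be simulated to accuracy $\varepsilon$ from $O(b/\varepsilon^2)$ copies of that state (Theorem 3.1).
- Aaronson's conjecture on random access codes holds (Corollary 3.2).
- $\mathsf{QRG}(1)/\mathsf{qpoly}$ does not contain all languages, so the quantum advice hypothesis holds for competing provers (Corollary 3.4).

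# 3 A Universal No-Prover

We construct the no-prover's strategy in Section 3.2, after explaining it in Section 3.1. Section 3.3 draws the consequences for quantum advice and is not needed in Chapter 4.

## 3.1 Motivation

Suppose the no-prover receives several copies of an unknown state and must refute one further copy. Assume first that the state comes from a known distribution. A best response has only $b$ qubits, so at some point an additional copy says little about it that the earlier copies have not already said. Approximate Recovery then produces a substitute response from the earlier copies. This strategy depends on the distribution, and a separating hyperplane removes that dependence.

The use of the chain rule over many copies is familiar from de Finetti theorems such as [6]. Jeronimo, Huang and Liu [19] recently combined recovery maps with a minimax argument in shadow tomography, where the recovered object is a classical label. Here it is a quantum message.

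## 3.2 One Measurement for All Best Responses

For $\xi\in\mathbf D(\mathcal X^{\otimes k})$, let $\bar\xi\in\mathbf D(\mathcal X)$ denote the average of its $k$ single-register marginals.

**Theorem 3.1 (Universal No-Prover).** Let $\mathcal N$ consist of $b$ qubits. Let $H$ be Hermitian on $\mathcal X\otimes\mathcal N$, with spectrum in an interval $J$ of length $\Delta$, and put
$$h(\rho)=\max_{\sigma\in\mathbf D(\mathcal N)}\langle H,\rho\otimes\sigma\rangle .$$
For every $k\ge1$ there is a Hermitian $M$ on $\mathcal X^{\otimes k}$, with spectrum in $J$, such that

1. $\langle M,\rho^{\otimes k}\rangle\le h(\rho)$ for all $\rho\in\mathbf D(\mathcal X)$;
2. $\langle M,\xi\rangle\ge h(\bar\xi)-\Delta\sqrt{b/k}$ for all $\xi\in\mathbf D(\mathcal X^{\otimes k})$.

In particular, $|\langle M,\rho^{\otimes k}\rangle-h(\rho)|\le\Delta\sqrt{b/k}$ for all $\rho$.

*Proof.* Call the registers $\mathsf X_1,\dots,\mathsf X_k$ and $\mathsf N$. A *strategy* is a list $\Phi=(\Phi_1,\dots,\Phi_k)$, where $\Phi_j$ is a channel from $\mathsf X_{<j}$ to $\mathsf N$. The channel $\Phi_1$ simply prepares a state. Strategies form a compact convex set.

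Define the Hermitian matrix $M_\Phi$ by
$$\langle M_\Phi,\xi\rangle=\frac1k\sum_{j=1}^k\big\langle H,(\Phi_j\otimes\mathrm{id}_{\mathsf X_j})(\xi_{\mathsf X_{\le j}})\big\rangle ,$$
where $H$ acts on $\mathsf X_j\mathsf N$ in the $j$th term. This expression is affine in $\Phi$. It lies in $J$ for every state $\xi$, so the spectrum of $M_\Phi$ lies in $J$. When $\xi=\rho^{\otimes k}$, each term has the form $\langle H,\rho\otimes\sigma\rangle$. Hence every strategy has property 1.

Put $\delta=\Delta\sqrt{b/k}$. We first obtain property 2 on average. Fix states $\xi^1,\dots,\xi^m$ and a probability vector $p$. Let $\sigma^l$ attain the maximum defining $h(\bar\xi^l)$, and consider the separable state
$$\omega=\sum_lp_l\,\xi^l\otimes\sigma^l .$$
Let $\iota_j=\operatorname I(\mathsf N:\mathsf X_j\mid\mathsf X_{<j})$ in this state. Parts 1 and 2 of Fact 1.1 give $\sum_j\iota_j\le b$.

Apply Approximate Recovery (Fact 1.2) with $\mathsf A=\mathsf X_j$, $\mathsf B=\mathsf X_{<j}$ and $\mathsf C=\mathsf N$, and then discard $\mathsf X_{<j}$. This yields a channel $\Phi_j$ with
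$$\|(\Phi_j\otimes\mathrm{id})(\omega_{\mathsf X_{\le j}})-\omega_{\mathsf X_j\mathsf N}\|_{\mathrm{tr}}\le2\sqrt{\iota_j}.$$
By (1) and the Cauchy–Schwarz inequality, the resulting strategy satisfies
$$\sum_lp_l\langle M_\Phi,\xi^l\rangle\ \ge\ \frac1k\sum_j\langle H,\omega_{\mathsf X_j\mathsf N}\rangle-\frac\Delta k\sum_j\sqrt{\iota_j}\ \ge\ \sum_lp_l\,h(\bar\xi^l)-\delta. \tag{3}$$

Next we remove the dependence on $p$. As $\Phi$ varies, the vectors
$$\big(\langle M_\Phi,\xi^l\rangle-h(\bar\xi^l)+\delta\big)_{l=1}^m$$
form a compact convex set $\mathcal K\subset\mathbb R^m$. Suppose that $\mathcal K$ misses the nonnegative orthant. Fact 1.4 then gives a vector $p$ with
$$\max_{z\in\mathcal K}\langle p,z\rangle<\inf_{z\ge0}\langle p,z\rangle.$$
This forces $p\ge0$ and $p\ne0$, and the infimum is zero. After scaling $p$ to a probability vector, we contradict (3).

So for every finite list of states, some strategy has property 2 on the whole list. The strategies that have property 2 at a given state form a closed set. By compactness, one strategy has it at every state. ∎

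## 3.3 Consequences for Quantum Advice

In an *$(a,b)$-protocol* for a partial function $f$, Alice sends Bob an $a$-qubit state depending on her input $x$. Bob holds $y$ and also receives $b\ge1$ qubits from a prover. If $f(x,y)=1$, some message of the prover makes Bob accept with probability at least $2/3$. If $f(x,y)=0$, no message makes him accept with probability above $1/3$.

**Corollary 3.2 (Optimal De-Merlinization).** If $f$ has an $(a,b)$-protocol, then it has a bounded-error one-way protocol with $O(ab)$ qubits and no prover. In particular, every $(a,b)$-protocol for $f(x,i)=x_i$, where $x\in\{0,1\}^N$, has $ab=\Omega(N)$.

*Proof.* Apply Theorem 3.1 to Bob's acceptance matrix on input $y$, with $J=[0,1]$ and $k=36b$. On $k$ copies of Alice's state, the measurement $\{M,I-M\}$ gives its first outcome with probability at least $1/2$ if $f(x,y)=1$, and at most $1/3$ if $f(x,y)=0$. A constant number of repetitions distinguishes these cases. The last claim follows from Fact 1.3. ∎

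This matches the classical protocol in [1], which has $a=O(N/b+\log N)$.

Property 2 of Theorem 3.1 allows entangled states. That feature lets us remove a second, opposing prover.

**Corollary 3.3 (Measuring the Value of a Game).** Let $0\le R\le I$ act on $\mathcal T\otimes\mathcal Y\otimes\mathcal N$, where $\mathcal Y$ and $\mathcal N$ have $a\geq1$ and $b\geq1$ qubits. Put
$$v(\tau)=\min_\rho\max_\sigma\langle R,\tau\otimes\rho\otimes\sigma\rangle .$$
For $0<\varepsilon\le1$ there are $K=O(ab^2/\varepsilon^6)$ and $0\le M\le I$ such that $|\langle M,\tau^{\otimes K}\rangle-v(\tau)|\le\varepsilon$ for all $\tau\in\mathbf D(\mathcal T)$.

*Proof.* Apply Theorem 3.1 to $R$, with $\mathcal X=\mathcal T\otimes\mathcal Y$ and $k=\lceil b/\varepsilon^2\rceil$, to obtain $M_1$. Define
$$g(\tau)=\min_{\zeta\in\mathbf D(\mathcal Y^{\otimes k})}\langle M_1,\tau^{\otimes k}\otimes\zeta\rangle .$$
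Taking $\zeta=\rho^{\otimes k}$ for an optimal $\rho$, property 1 gives $g(\tau)\le v(\tau)$. The average marginal of $\tau^{\otimes k}\otimes\zeta$ is $\tau\otimes\bar\zeta$, so property 2 gives $g(\tau)\ge v(\tau)-\varepsilon$.

Now apply the theorem to $I-M_1$, with $\mathcal X=\mathcal T^{\otimes k}$, with $\mathcal Y^{\otimes k}$ as the responding space, and with $k'=\lceil ak/\varepsilon^2\rceil$ copies. We obtain $M_2$ such that
$$1-g(\tau)-\varepsilon\le\langle M_2,\tau^{\otimes kk'}\rangle\le1-g(\tau).$$
Take $M=I-M_2$ and $K=kk'$. ∎

**Corollary 3.4.** Some language is not in $\mathsf{QRG}(1)/\mathsf{qpoly}$.

*Proof.* Fix a uniform verifier with errors $c,s$, and let $\gamma=1-c-s$. For each input $w$ of length $\ell$, apply Corollary 3.3 to its rejection matrix, with the advice in $\mathcal T$ and $\varepsilon=\gamma/4$. Repeating the resulting measurement $O(1/\gamma^2)$ times decides $w$, with probability at least $2/3$, from polynomially many copies of any correct advice state.

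Suppose every subset of $\{0,1\}^\ell$ had a correct advice state for this verifier. These copies would then form a random access code for $2^\ell$ bits on polynomially many qubits. By Fact 1.3, this is impossible for all large $\ell$.

There are countably many verifiers and error functions. Assign each choice its own large length, and define the language at that length to be a subset with no correct advice. ∎

# 4 A Lower Bound for the Third Level

Section 4.1 introduces a problem of $\Pi_2^{\mathsf p}$ type. Section 4.2 develops two modifications of a verifier. In Section 4.3 we show that redrawing one block of the input has little effect on refutability, and in Section 4.4 we deduce the separations.

## 4.1 The Marked-Rows Problem

Let $n=2^\ell$. Let $m$ be an integer within $1$ of $n\ln(6n)$, computed by a fixed algorithm in time polynomial in $\ell$.

> **Problem.** MARKED-ROWS$(\ell)$.
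>
> **Input.** A table of $n$ rows, each with $m$ cells of $\ell$ bits. A cell is *marked* if all its bits are 1. A row is *empty* if it has no marked cell.
>
> **Output.** "Accept" if no row is empty, and "reject" otherwise.

In a uniformly random table, each cell is marked with probability $1/n$ and each row is empty with probability $\pi=(1-1/n)^m$. Since $n\pi\to1/6$, all large $\ell$ satisfy
$$\tfrac18\le n\pi\le\tfrac14. \tag{4}$$

## 4.2 Two Modifications of a Verifier

### 4.2.1 Error Reduction

Since the set of legal messages is arbitrary, the usual amplification argument for $\mathsf{QMA}$ applies to query games.

**Lemma 4.1 (Robustness).** Let $\gamma=1-c-s>0$ and $d=\lceil6/\gamma^2\rceil$. For every $(a,b,q)$-game there is a $(da,db,dq)$-game that solves, with errors $(\frac1{20},\frac1{20})$, every instance that the first game solves with errors $(c,s)$.

*Proof.* The new verifier runs $d$ copies of the old one and rejects if at least $(c+\gamma/2)d$ of them reject. The legal messages are the states $\rho^{\otimes d}$ with $\rho\in\mathcal S$.

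Fix $\rho$ and $x$. Each copy performs the same measurement $\{B,I-B\}$ on its part of the no-prover's message, and the largest eigenvalue of $B$ is $r(\rho,x)$. The new rejection matrix on $\mathcal N^{\otimes d}$ is a sum of tensor products of $B$ and $I-B$. It is therefore diagonal in a product eigenbasis.

Its largest eigenvalue is the probability that $d$ independent coins of bias $r(\rho,x)$ show at least $(c+\gamma/2)d$ heads. By Hoeffding's inequality, this is at most $e^{-3}<\frac1{20}$ if $r(\rho,x)\le c$, and at least $1-e^{-3}$ if $r(\rho,x)\ge c+\gamma$. ∎

### 4.2.2 Erasing Part of the Input

We will need to estimate refutability without knowing the input on a set $U\subseteq\Gamma$. To do so, we halt the verifier whenever he queries $U$ and fine the no-prover an amount $\beta$.

The matrices $W_{x,e}$ below express the query magnitudes of Bennett, Bernstein, Brassard and Vazirani [4]. Inequality (6) is Gao's union bound [8], and our proof of it follows O'Donnell and Venkateswaran [24].

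**Lemma 4.2 (Erasure).** Fix an $(a,b,q)$-verifier and $\beta>0$. There are Hermitian matrices $H_{x,U}$ and positive semidefinite matrices $W_{x,e}$ on $\mathcal Y\otimes\mathcal N$ with the following properties, where $W_{x,U}=\sum_{e\in U}W_{x,e}$.

1. $H_{x,U}$ does not depend on the bits of $x$ in $U$, and $-\beta I\le H_{x,U}\le I$.
2. $W_{x,\Gamma}\le qI$.
3. $R_x-\frac q\beta I-8\beta W_{x,U}\ \le\ H_{x,U}\ \le\ R_x+\frac q\beta I$.

*Proof.* Let $\Pi_e$ project the address register onto $e$, and let $\Pi_U=\sum_{e\in U}\Pi_e$. Let $C$ be the verifier's whole circuit and let $G_j$ be the part preceding the $j$th query. Obtain $\tilde C$ from $C$ by replacing every $O_x$ with $O_x(I-\Pi_U)$. Then $\tilde C$ is a contraction that does not depend on the bits in $U$.

For $v\in\mathcal Y\otimes\mathcal N$, write $u=v\otimes|0\rangle$ and define
$$v^*H_{x,U}v=\|\Pi_{\mathrm{reject}}\tilde Cu\|^2-\beta\big(\|u\|^2-\|\tilde Cu\|^2\big),\qquad v^*W_{x,e}v=\sum_{j=1}^q\|\Pi_eG_ju\|^2 .$$
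Properties 1 and 2 are immediate.

For property 3, let $v$ be a unit vector and put $\lambda=1-\|\tilde Cu\|^2$ and $\kappa=v^*W_{x,U}v$. The projections $P_j=G_j^*(I-\Pi_U)G_j$ satisfy
$$\tilde C=CP_q\cdots P_1,\qquad\sum_j\|(I-P_j)u\|^2=\kappa.$$
Set $u_0=u$, $u_j=P_ju_{j-1}$ and $d_j=(I-P_j)u_{j-1}$. Then $\sum_jd_j=u-u_q$ and $\sum_j\|d_j\|^2=\lambda$.

It follows that $\|Cu-\tilde Cu\|=\|u-u_q\|\le\sqrt{q\lambda}$, and hence
$$\big|\,v^*R_xv-\|\Pi_{\mathrm{reject}}\tilde Cu\|^2\,\big|\le2\sqrt{q\lambda}\le\frac q\beta+\beta\lambda. \tag{5}$$
Moreover,
$$\lambda\le2-2\|u_q\|\le2\operatorname{Re}\langle u,u-u_q\rangle=2\sum_j\operatorname{Re}\langle(I-P_j)u,d_j\rangle\le2\sqrt{\kappa\lambda},$$
so that
$$\lambda\le4\kappa. \tag{6}$$
By (5), the quantity $v^*H_{x,U}v$ lies between $v^*R_xv-q/\beta-2\beta\lambda$ and $v^*R_xv+q/\beta$. Substituting (6) completes the proof. ∎

## 4.3 Redrawing One Block

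The next theorem is a quantum counterpart of the classical arguments of Paturi, Pudlák and Zane [25] and of Meir and Wigderson [21]. Hiding a sparse random set from a quantum query algorithm is also a known device in lower bounds with advice [23]. The new ingredient is the Universal No-Prover.

**Theorem 4.3 (Resampling).** Fix an $(a,b,q)$-verifier and an arbitrary map $x\mapsto\rho_x\in\mathbf D(\mathcal Y)$. Partition $\Gamma$ into $n$ blocks, and let $X$ be a random input whose blocks $X_1,\dots,X_n$ are independent. Obtain $X'$ by choosing $i$ uniformly and replacing $X_i$ with an independent copy. Then
$$\big|\mathbb E\,r(\rho_X,X)-\mathbb E\,r(\rho_X,X')\big|\le41\left(\frac{abq^6}{n}\right)^{1/10}.$$

*Proof.* Let $\varepsilon=(abq^6/n)^{1/10}$. We may assume $\varepsilon<1$. Set
$$\beta=\frac q\varepsilon,\qquad k=\left\lceil\frac{bq^2}{\varepsilon^4}\right\rceil,\qquad t=\left\lceil\frac{abq^4}{\varepsilon^8}\right\rceil .$$
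Each rounding costs at most a factor of two. Since $n=abq^6/\varepsilon^{10}$, we have $t\le n$ and $t/n\le2\varepsilon^2/q^2$.

Given $i$, choose a uniformly random set $T$ of $t$ blocks containing $i$, independently of $X$ and $X'$. Let $U$ consist of the addresses in the blocks of $T\setminus\{i\}$.

The spectrum of each matrix $H_{z,U}$ from the Erasure Lemma lies in an interval of length $1+\beta\le2\beta$. For each such matrix, fix an observable $M_{z,U}$ on $\mathcal Y^{\otimes k}$ as in Theorem 3.1. We make the same choice for equal matrices, so $M_{z,U}$ does not depend on the bits of $z$ in $U$.

For $Z\in\{X,X'\}$ we compare three random variables:
$$r_Z=r(\rho_X,Z),\qquad h_Z=\max_\sigma\langle H_{Z,U},\rho_X\otimes\sigma\rangle,\qquad g_Z=\langle M_{Z,U},\rho_X^{\otimes k}\rangle .$$

*First comparison.* Let $\sigma_Z$ attain the maximum in $r(\rho_X,Z)$, chosen as a function of $X$ and $Z$ only. Property 3 of the Erasure Lemma gives
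$$|r_Z-h_Z|\le\frac q\beta+8\beta\langle W_{Z,U},\rho_X\otimes\sigma_Z\rangle .$$
Conditioned on $X$, $X'$ and $i$, each address lies in $U$ with probability at most $\frac{t-1}{n-1}\le\frac tn$. By property 2,
$$\mathbb E|r_Z-h_Z|\le\frac q\beta+\frac{8\beta qt}{n}\le17\varepsilon. \tag{7}$$

*Second comparison.* The Universal No-Prover (Theorem 3.1) gives
$$|h_Z-g_Z|\le2\beta\sqrt{b/k}\le2\varepsilon. \tag{8}$$

*Third comparison.* It remains to compare $\mathbb E\,g_X$ with $\mathbb E\,g_{X'}$. Condition on $T$ and on all blocks of $X$ outside $T$. The blocks in $T$ remain independent, and $i$ is uniform in $T$ and independent of them.

Under this conditioning, $M_{Z,U}$ is determined by $i$ and the value $y$ of the $i$th block of $Z$. Write it as $M^{i,y}$. Define the states
$$\xi=\mathbb E\big[\rho_X^{\otimes k}\big],\qquad\xi^{j,y}=\mathbb E\big[\rho_X^{\otimes k}\mid X_j=y\big].$$
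The redrawn block is independent of $\rho_X$. The difference of the conditional expectations of $g_X$ and $g_{X'}$ is therefore
$$\frac1t\sum_{j\in T}\sum_y\Pr[X_j=y]\,\langle M^{j,y},\xi^{j,y}-\xi\rangle. \tag{9}$$

Let $\mathsf Q$ be the $ka$-qubit register holding $\rho_X^{\otimes k}$. Fact 1.1 gives
$$\sum_y\Pr[X_j=y]\,\|\xi^{j,y}-\xi\|_{\mathrm{tr}}\le\sqrt{2\operatorname I(X_j:\mathsf Q)},\qquad\sum_{j\in T}\operatorname I(X_j:\mathsf Q)\le ka .$$
By (1) and Cauchy–Schwarz, (9) has absolute value at most $\beta\sqrt{2ka/t}$. Since $ka/t\le2\varepsilon^4/q^2$, averaging over the conditioning yields
$$|\mathbb E\,g_X-\mathbb E\,g_{X'}|\le2\varepsilon. \tag{10}$$

Using (7) and (8) for both values of $Z$, together with (10), gives a total of at most $2(17\varepsilon+2\varepsilon)+2\varepsilon\le41\varepsilon$. ∎

## 4.4 The Separations

### 4.4.1 A Query Lower Bound

**Theorem 4.4 (Hardness of Marked Rows).** Let $\ell$ be large enough that (4) holds. Suppose that an $(a,b,q)$-game solves MARKED-ROWS$(\ell)$ with errors $(\frac1{20},\frac1{20})$ on all but a $\frac1{30}$ fraction of tables. Then $abq^6=\Omega(2^\ell)$.

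*Proof.* Call a table *bad* if the game does not solve it. For each yes-instance $x$ that is not bad, choose $\rho_x\in\mathcal S$ with $r(\rho_x,x)\le\frac1{20}$. For every other table, choose $\rho_x\in\mathcal S$ arbitrarily.

Let $X$ be a uniform table. By (4), it is a no-instance with probability at most $\frac14$. Hence
$$\mathbb E\,r(\rho_X,X)\le\tfrac1{20}+\tfrac14+\tfrac1{30}=\tfrac13. \tag{11}$$

We redraw a uniformly chosen row $i$ in two stages. First replace it with an independent, uniformly random *empty* row, and call the result $X^\circ$. This table is always a no-instance. It has a second empty row with probability at most $\frac14$. If $x$ has exactly one empty row, then
$$\Pr[X^\circ=x]=\frac{\Pr[X=x]}{n\pi}\le8\Pr[X=x].$$
Thus $X^\circ$ is bad with probability at most $\frac14+\frac8{30}$. When it is not bad, soundness applies to every legal message, including $\rho_X$. Therefore
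$$\mathbb E\,r(\rho_X,X^\circ)\ge1-\tfrac1{20}-\tfrac14-\tfrac8{30}=\tfrac{13}{30}. \tag{12}$$

Second, overwrite each cell in row $i$ of $X^\circ$ with all ones, independently with probability $1/n$. Call the result $X'$. The cells of that row are now independent and uniform, so $(X,X')$ is distributed as in Theorem 4.3, with the rows as blocks.

Let $U$ be the set of addresses in the overwritten cells. Apply the Erasure Lemma with $\beta=\sqrt n/2$. Since $H_{X',U}=H_{X^\circ,U}$, we obtain
$$R_{X'}\ \ge\ H_{X^\circ,U}-\tfrac q\beta I\ \ge\ R_{X^\circ}-\tfrac{2q}\beta I-8\beta W_{X^\circ,U}.$$
Evaluate this inequality on $\rho_X\otimes\sigma$, where $\sigma$ attains $r(\rho_X,X^\circ)$. Given $X$, $i$ and $X^\circ$, each address lies in $U$ with probability at most $1/n$. Hence
$$\mathbb E\,r(\rho_X,X')\ge\mathbb E\,r(\rho_X,X^\circ)-\frac{2q}\beta-\frac{8\beta q}n\ge\frac{13}{30}-\frac{8q}{\sqrt n}. \tag{13}$$

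Let $\varepsilon=(abq^6/n)^{1/10}$. If $\varepsilon\ge1$ we are done. Otherwise $q/\sqrt n\le\varepsilon^5\le\varepsilon$. Combining (11) and (13) with the Resampling Theorem gives $\frac1{10}\le49\varepsilon$, so $abq^6\ge n/490^{10}$. ∎

### 4.4.2 Random Oracles

The passage to random oracles follows the method of Bennett and Gill [5].

**Theorem 4.5.** With probability one over a uniformly random oracle $A$, we have $(\Pi_2^{\mathsf p})^A\not\subseteq\mathsf{Q\Sigma}_3^A$.

*Proof.* For each $\ell$, reserve a set $\Gamma_\ell$ of oracle addresses encoding the tuples $(\ell,\text{row},\text{cell},\text{bit})$. These sets are disjoint, and $A$ restricted to $\Gamma_\ell$ is an instance of MARKED-ROWS$(\ell)$. Let $L(A)$ consist of the strings $1^\ell$ for which this is a yes-instance.

Membership says that for every row there is a cell whose $\ell$ bits are all 1. Hence $L(A)\in(\Pi_2^{\mathsf p})^A$ for every $A$.

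Fix a uniform three-register oracle verifier and errors $c,s$. Let $\mathcal G$ be the event that they witness $L(A)\in\mathsf{Q\Sigma}_3^A$. There are countably many such choices, so it suffices to prove $\Pr[\mathcal G]=0$.

Suppose otherwise. By the Lebesgue density theorem, there is an assignment to finitely many oracle bits conditioned on which $\mathcal G$ has probability at least $\frac{29}{30}$. For all large $\ell$, none of those bits lies in $\Gamma_\ell$. By averaging, we can then fix all oracle bits outside $\Gamma_\ell$ so that the verifier is correct on $1^\ell$ for at least a $\frac{29}{30}$ fraction of tables.

Absorb the fixed bits into the verifier's unitaries. By (2), the result is a query game whose legal messages are the product states. Its parameters $a$, $b$, $q$ and $1/(1-c-s)$ are bounded by a polynomial in $\ell$. Robustness (Lemma 4.1) reduces both errors to $\frac1{20}$ while keeping $a,b,q$ polynomial. For large $\ell$, this contradicts Theorem 4.4. ∎

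**Corollary 4.6.** With probability one, the following hold relative to a random oracle.

1. $\mathsf{QRG}(1)$ contains neither $\Sigma_2^{\mathsf p}$ nor $\Pi_2^{\mathsf p}$, and $\mathsf{QRG}(1)\ne\mathsf{PSPACE}$.
2. $\mathsf{Q\Sigma}_2\subsetneq\mathsf{Q\Sigma}_3\subsetneq\mathsf{Q\Sigma}_4$ and $\mathsf{Q\Sigma}_3\ne\mathsf{Q\Pi}_3$.

*Proof.* Adding an ignored message shows that $\mathsf{Q\Sigma}_k\cup\mathsf{Q\Pi}_k\subseteq\mathsf{Q\Sigma}_{k+1}$ relative to every oracle. The class $\mathsf{QRG}(1)=\mathsf{Q\Sigma}_2$ is closed under complement, and $\Pi_2^{\mathsf p}\subseteq\mathsf{PSPACE}$. Part 1 now follows from Theorem 4.5.

For part 2 we check that $\Sigma_2^{\mathsf p}\subseteq\mathsf{Q\Sigma}_3$ relative to every oracle, using a repeated message as in [11, 12]. Let membership be given by $\exists y\,\forall z\,P(y,z)$. The verifier measures his three registers, obtaining $y$, $z$ and $y'$, and accepts if $y=y'$ and $P(y,z)$ holds. On yes-instances the value is 1.

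On no-instances, use (2), and let $p,p'$ be the distributions of $y,y'$. Put $\theta_y=\sqrt{p_yp'_y}$, so that $\sum_y\theta_y\le1$. Let $y^*$ maximize $\theta_y$, and have the no-prover send a $z$ for which $P(y^*,z)$ fails. The verifier accepts with probability at most
$$\sum_{y\ne y^*}\theta_y^2\le\theta_{y^*}(1-\theta_{y^*})\le\tfrac14 .$$

Thus $\mathsf{Q\Sigma}_3$ contains $\Sigma_2^{\mathsf p}$, while $\mathsf{Q\Sigma}_2$ does not. Likewise $\mathsf{Q\Pi}_3$ and $\mathsf{Q\Sigma}_4$ contain $\Pi_2^{\mathsf p}$, while $\mathsf{Q\Sigma}_3$ does not. ∎

# 5 Conclusion

A no-prover who sees a few copies of his opponent's state is nearly as strong as one who knows it exactly. From this we deduced that, relative to a random oracle, three alternating quantum proofs cannot simulate $\Pi_2^{\mathsf p}$. One-turn quantum games therefore fall short of $\mathsf{PSPACE}$ in that setting.

The same result shows that the verifier's message in a short quantum game matters. By forwarding the yes-prover's classical string to the no-prover, such a game decides $\Sigma_2^{\mathsf p}$ relative to every oracle. By Corollary 4.6, a one-turn game cannot.

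## 5.1 Open Problems

### 5.1.1 Higher Levels

We prove no lower bound against $\mathsf{Q\Sigma}_4$ or any higher level. At the fourth level the no-prover sends two unentangled states, and the recovery channels in Theorem 3.1 need not keep them unentangled. Can the best *product* response to an unknown state be evaluated from polynomially many copies? A positive answer would also show that $\mathsf{QMA}(2)/\mathsf{qpoly}$ does not contain all languages, which is the other case left open in [1].

### 5.1.2 Is $\mathsf{QRG}(1)$ Equal to $\mathsf{PSPACE}$?

Without an oracle, a separation would imply $\mathsf P\ne\mathsf{PSPACE}$. Our result shows that a proof of equality cannot relativize, but it does not exclude a proof by arithmetization. Does the lower bound survive when the verifier may query a low-degree extension of the input?

### 5.1.3 The Exact Tradeoff

We have not optimized the exponent of $q$ in Theorem 4.4. What is the true tradeoff among the two message lengths and the number of queries?

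# Bibliography

[1] S. Aaronson. QMA/qpoly ⊆ PSPACE/poly: de-Merlinizing quantum protocols. *CCC*, 2006. arXiv:quant-ph/0510230.

[2] S. Aaronson, D. Ingram, and W. Kretschmer. The acrobatics of BQP. *CCC*, 2022.

[3] A. Agarwal and S. Ben-David. Oracle separations for the quantum-classical polynomial hierarchy. arXiv:2410.19062, 2024.

[4] C. Bennett, E. Bernstein, G. Brassard, and U. Vazirani. Strengths and weaknesses of quantum computing. *SIAM Journal on Computing*, 26(5), 1997.

[5] C. Bennett and J. Gill. Relative to a random oracle $A$, $\mathsf P^A\ne\mathsf{NP}^A\ne\mathsf{coNP}^A$ with probability 1. *SIAM Journal on Computing*, 10(1), 1981.

[6] F. Brandão and A. Harrow. Quantum de Finetti theorems under local measurements with applications. *STOC*, 2013.

[7] O. Fawzi and R. Renner. Quantum conditional mutual information and approximate Markov chains. *Communications in Mathematical Physics*, 340, 2015.

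[8] J. Gao. Quantum union bounds for sequential projective measurements. *Physical Review A*, 92, 2015.

[9] S. Gharibian, M. Santha, J. Sikora, A. Sundaram, and J. Yirka. Quantum generalizations of the polynomial hierarchy with applications to QMA(2). *Computational Complexity*, 31, 2022. arXiv:1805.11139.

[10] S. Ghosh and J. Watrous. Complexity limitations on one-turn quantum refereed games. *Theory of Computing Systems*, 67, 2023.

[11] S. Grewal and D. Rudolph. On the pure quantum polynomial hierarchy and quantified Hamiltonian complexity. arXiv:2510.06522, 2025.

[12] S. Grewal and J. Yirka. The entangled quantum polynomial hierarchy collapses. *CCC*, 2024. arXiv:2401.01453.

[13] G. Gutoski. *Short Quantum Games*. Master's thesis, University of Calgary, 2005.

[14] G. Gutoski and J. Watrous. Quantum interactive proofs with competing provers. *STACS*, 2005.

[15] G. Gutoski and X. Wu. Parallel approximation of min-max problems. *Computational Complexity*, 22, 2013.

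[16] A. Harrow, C. Lin, and A. Montanaro. Sequential measurements, disturbance and property testing. *SODA*, 2017.

[17] J. Håstad, B. Rossman, R. Servedio, and L.-Y. Tan. An average-case depth hierarchy theorem for Boolean circuits. *Journal of the ACM*, 64(5), 2017.

[18] R. Jain and J. Watrous. Parallel approximation of non-interactive zero-sum quantum games. *CCC*, 2009.

[19] F. G. Jeronimo, Q. Huang, and L. Liu. Dimension-free polylogarithmic quantum shadow tomography. arXiv:2608.06345, 2026.

[20] Y. Liu. Two messages suffice for quantum interactive proof systems. arXiv:2611.31236, 2026.

[21] O. Meir and A. Wigderson. Prediction from partial information and hindsight, with application to circuit lower bounds. *Computational Complexity*, 28, 2019.

[22] A. Nayak. Optimal lower bounds for quantum automata and random access codes. *FOCS*, 1999.

[23] A. Nayebi, S. Aaronson, A. Belovs, and L. Trevisan. Quantum lower bound for inverting a permutation with advice. *Quantum Information and Computation*, 15, 2015.

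[24] R. O'Donnell and R. Venkateswaran. The quantum union bound made easy. *SOSA*, 2022.

[25] R. Paturi, P. Pudlák, and F. Zane. Satisfiability coding lemma. *FOCS*, 1997.

[26] R. Raz. Quantum information and the PCP theorem. *FOCS*, 2005.

[27] R. T. Rockafellar. *Convex Analysis*. Princeton University Press, 1970.

[28] J. Watrous. *The Theory of Quantum Information*. Cambridge University Press, 2018.
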